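\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}

\title[Discretization of noncommutative $L_p$ norms]{Noncommutative $L_p$ norms admit no computable discretization bound for $p\ne2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\in(0,\infty)$, $p\ne2$, we show that there is no computable function $m(N)$ such that every $N$-dimensional subspace of the Schatten class $S_p$ embeds with bounded distortion into $S_p^{m(N)}$. This remains true for distortion $N^{1/g(N)}$, where $g$ is any computable nondecreasing unbounded function, and for subspaces satisfying the Nikolskii inequality
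\[
\|f\|_\infty\le(2N)^{1/p}\|f\|_{L_p(\tau)}.
\]
The case $p=1$ answers a question of Naor, Pisier and Schechtman. We obtain a similar result for finite sets of matrices, and we find a noncommutative $L_p$ space with $N$-dimensional subspaces at distance at least $N^{c(p)}$ from all subspaces of $S_p$. The proofs combine a dimension-free stability estimate for Clarkson's inequality with tensor powers and the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
\end{abstract}
\maketitle

\section{Introduction}

For $0<p<\infty$, let $S_p^m$ be the space of complex $m\times m$ matrices with
\[
\|x\|_p:=(\tr|x|^p)^{1/p},\qquad |x|:=(x^*x)^{1/2}.
\]
Given a finite-dimensional real normed or quasi-normed space $X$, let $D_p(X,m)$ be the infimum of all $K$ for which there are a measure space $(\Omega,\nu)$ and a measurable family of real-linear maps $T_\omega\colon X\to S_p^m$ with
\begin{equation}\label{eq-def}
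\|f\|^p\le\int_\Omega\|T_\omega f\|_p^p\,\nu(d\omega)\le K^p\|f\|^p
\quad\forall f\in X.
\end{equation}
This covers embeddings into $S_p^m$, as well as weighted discretization by any number of matrix-valued samples of size $m$.

Our main result reads as follows. Here $\tau$ is the normalized trace, $\|f\|_{L_p(\tau)}:=\tau(|f|^p)^{1/p}$, and $\|f\|_\infty$ is the operator norm.

\begin{theorem}\label{th-main}
Let $p\in(0,\infty)$, $p\ne2$, and let $F,g\colon\mathbb N\to\mathbb N$ be computable functions, with $g$ nondecreasing and unbounded. Then, for every sufficiently large $N$, there is an $N$-dimensional real space $X$ of Hermitian matrices, equipped with $\|\cdot\|_{L_p(\tau)}$, such that
\begin{equation}\label{eq-nik}
\|f\|_\infty\le(2N)^{1/p}\|f\|_{L_p(\tau)}\quad\forall f\in X
\end{equation}
and
\[
D_p(X,F(N))>N^{1/g(N)}.
\]
\end{theorem}

For instance, $F(N)$ may be a tower of exponentials of height $N$, while $g(N)$ is of order $\log\log\log N$.

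\subsection{Consequences and applications}

If the matrices in $X$ commute, then $X$ is a space of functions on a finite probability space. In that case, for $p>2$, Dai, Kosov and Murasko \cite[Corollary~1.3]{DKM} deduce from \eqref{eq-nik} that $C(p,\varepsilon)N\log(2N)$ random points discretize the $L_p$ norm with accuracy $\varepsilon$. Theorem~\ref{th-main} shows that, without commutativity, no computable bound of this kind holds, even if point evaluations are replaced by arbitrary linear maps.

Sampling is also the classical tool for embedding $N$-dimensional subspaces of $L_p$ into $\ell_p^m$, see \cite{Sch,BLM,Tal}. The optimal order
\[
m\le C(p,\varepsilon)N^{\max\{1,p/2\}}
\]
for distortion $1+\varepsilon$ was recently obtained in \cite{RR} for $p=1$, in \cite{DK1,DK2} for the remaining $p<2$, and in \cite{PT} for $p>2$. To state the noncommutative problem, let $S_p$ be the Schatten class on $\ell_2$. Let $m_p(N,K)$ be the least $m$ such that every $N$-dimensional subspace of $S_p$ embeds linearly into $S_p^m$ with distortion at most $K$.

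\begin{corollary}\label{cor-embedding}
Let $p\in(0,\infty)$, $p\ne2$, and $K>1$. For real or complex scalars and for every computable function $F$, one has $m_p(N,K)>F(N)$ for all sufficiently large $N$.
\end{corollary}

Naor, Pisier and Schechtman \cite{NPS} asked whether Talagrand's theorem \cite{Tal} has a counterpart for $S_1$, and in particular whether $m_1(N,K)$ is polynomial in $N$ for some constant $K$. Corollary~\ref{cor-embedding} gives a negative answer. The closest earlier result is due to Regev and Vidick \cite{RV}. Using Clifford algebras and ideas from nonlocal games, they proved an exponential lower bound for $p=1$ and distortion $1+N^{-C}$. To our knowledge, no superpolynomial lower bound was known for large fixed distortion, for any finite $p$.

The obstruction persists for nonlinear embeddings of finite sets.

\begin{corollary}\label{cor-metric}
Let $p\in[1,\infty)$, $p\ne2$.

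{\rm(1)} Let $F$ and $g$ be as in Theorem~\ref{th-main}. For every sufficiently large $n$, there is a set of at most $n$ Hermitian matrices, with mutual $S_p$ distances in $[1,n]$, which has no bi-Lipschitz embedding into $S_p^{F(n)}$ with distortion at most $(\log_2n)^{1/g(n)}$.

{\rm(2)} Let $p$ be rational and let $K\ge2$ be an integer. No algorithm halts on every finite metric space with integer distances, accepts the spaces that embed into $S_p$ with distortion at most $2$, and rejects those that do not embed into $S_p$ with distortion at most $K$.
\end{corollary}

For $p=1$ and distortion $K$, the main theorem of \cite{NPS} gives the lower bound $n^{c/K^2}$, which applies to the dimension of an arbitrary target subspace of $S_1$. Part (1) concerns the size of the target matrices. The map $x\mapsto\frac1{2M}I+\varepsilon\operatorname{diag}(x,-x)$, applied to $M\times M$ matrices with small $\varepsilon$, turns our sets into sets of quantum states. Thus the trace distances between $n$ states cannot in general be reproduced, up to any constant factor, in a computably bounded dimension.

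The same method applies to general noncommutative $L_p$ spaces.

\begin{theorem}\label{th-representability}
There is a von Neumann algebra $\mathcal M$ with a faithful normal tracial state $\tau$ that has the following property. For every $p\in(0,\infty)$, $p\ne2$, and all sufficiently large $N$, the space $L_p(\mathcal M,\tau)$ contains a subspace of dimension at most $N$ whose every linear embedding into $S_p$ has distortion at least $N^{c(p)}$.
\end{theorem}

Kirchberg \cite{Kir} showed that the Connes embedding problem is equivalent to the almost isometric finite representability in $S_1$ of all preduals of von Neumann algebras. The negative solution of that problem in \cite{MIP} therefore gives, for $p=1$, a subspace that requires some distortion larger than $1$. Theorem~\ref{th-representability} excludes finite representability with any constant, for every $p\ne2$.

\subsection{Strategy of the proof and organization of the paper}

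Put $q:=p/2$ and $\sigma:=\operatorname{sign}(p-2)$. For two vectors of a normed or quasi-normed space, let
\[
\Delta(x,y):=\sigma\Bigl(\frac{\|x+y\|^p+\|x-y\|^p}{2}-\|x\|^p-\|y\|^p\Bigr).
\]
In $S_p$, Clarkson's inequality states that $\Delta(x,y)\ge0$, and equality forces $x$ and $y$ to have orthogonal supports. This goes back to McCarthy \cite{McC} and underlies Yeadon's description of isometries \cite{Yea}. We need a quantitative form that does not depend on the size of the matrices.

\begin{theorem}\label{th-clarkson}
Let $p\in(0,\infty)$, $p\ne2$, and let $x,y\in S_p^m$ satisfy $\|x\|_p,\|y\|_p\le1$. Then $\Delta(x,y)\ge0$ and
\[
\tr\bigl(|x|^q|y|^q\bigr)+\bigl\||x+y|^q-|x|^q-|y|^q\bigr\|_2^2
\le C(p)\Delta(x,y)^{1/2}.
\]
\end{theorem}

This estimate is proved in Section~\ref{sect-clarkson}. In Section~\ref{sect-lower} we use it to obtain all the results above. The one deep external ingredient is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. It yields small systems of orthogonality relations between projections that have matrix solutions, but no approximate solutions of moderate size. The idea of using nonlocal games against dimension reduction comes from \cite{RV}.

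Theorem~\ref{th-clarkson} converts such a system into an inequality
\[
\sum_i\|Tv_i\|_p^p\le\sum_j\|Tw_j\|_p^p,
\]
which holds for \emph{every} linear map $T$ into $S_p^m$ and is slightly violated by the exact solution. An inequality of this form passes to multilinear maps with the same $m$. Since $L_p$ norms are multiplicative on elementary tensors, the violation grows exponentially under tensor powers. This is how we pass from almost isometric embeddings to large distortion.

Section~\ref{sect-examples} explains why the restrictions on $p$, on $F$ and on the distortion are needed.

\subsection{Notation}

We write $[n]:=\{1,\ldots,n\}$. A \emph{positive} matrix is a positive semidefinite one, and $A\le B$ means that $B-A$ is positive. We often use that $\||x|^q\|_2^2=\|x\|_p^p$, and that $0\le A\le B$ implies $\|A\|_2\le\|B\|_2$. Linear maps are real-linear. Note that $D_p(X,m)$ is nonincreasing in $m$ and does not decrease when $X$ is enlarged.

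A \emph{tracial algebra} $(\mathcal M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. Its elements are measured by $\|f\|_{L_p(\tau)}=\tau(|f|^p)^{1/p}$, and tensor products carry the product trace. Except in the proof of Theorem~\ref{th-representability}, only finite-dimensional algebras are needed.

The symbols $c(p)$, $C(p)$, with or without subscripts, stand for positive numbers determined by $p$. Those without subscripts may vary between formulas.

\section{Lower bounds for discretization}\label{sect-lower}

\subsection{Games and their representations}

A \emph{game} consists of a set of questions $[n]$, a set of answers $[l]$, a probability distribution $\pi$ on $[n]^2$ with rational values, and a set $L$ of \emph{losing} quadruples $(s,t,a,b)\in[n]^2\times[l]^2$, each with $\pi(s,t)>0$. Its \emph{size} is $\max\{n,l\}$.

A \emph{representation} of the game in a tracial algebra is a family of self-adjoint projections $P^s_a$ such that
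\begin{equation}\label{eq-rep}
\sum_{a=1}^lP^s_a=1\quad\forall s\in[n],
\qquad
P^s_aP^t_b=0\quad\forall(s,t,a,b)\in L.
\end{equation}
A \emph{strategy of dimension $m$} consists of positive $m\times m$ matrices $\xi$ and $E^s_a$ with $\|\xi\|_2=1$ and $\sum_aE^s_a=I$ for every $s$. Its \emph{loss} is
\[
\sum_{(s,t,a,b)\in L}\pi(s,t)\tr\bigl(E^s_a\xi E^t_b\xi\bigr).
\]
We call the game \emph{$m$-hard} if every strategy of dimension $m$ has loss at least $1/2$. An $m$-hard game is $m'$-hard for $m'\le m$, since $\xi$ can be padded with zeros. For given $m$, hardness is a first-order statement about real numbers with rational coefficients, so it is decidable by Tarski's theorem.

\begin{theorem}[{\cite[Section~12]{MIP}}]\label{th-mip}
There is an algorithm that assigns a game to each Turing machine in such a way that

{\rm(1)} if the machine halts on the empty input, then the game has a representation in a matrix algebra;

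{\rm(2)} otherwise, the game is $m$-hard for every $m$.
\end{theorem}

Let us match this with the language of \cite{MIP}, regarding the question sets of the two players as disjoint. Identify a vector $\psi\in\mathbb C^m\otimes\mathbb C^m$ with its coefficient matrix $h$, so that $(E\otimes E')\psi$ corresponds to $Eh(E')^{\mathsf T}$. Our strategies are then particular tensor product strategies, and (2) follows from the bound $1/2$ for the quantum value. In the halting case, \cite{MIP} provides a finite-dimensional projective and consistent strategy of value one. Its projections satisfy $P^s_ah=h(P^s_a)^{\mathsf T}$, and hence commute with $hh^*$. They also satisfy $P^s_aP^t_bh=0$ on $L$. Their restrictions to the range of $h$ satisfy \eqref{eq-rep}.

The next lemma follows by a standard diagonal argument.

\begin{lemma}\label{lem-hard}
Let $G\colon\mathbb N\to\mathbb N$ be computable. For every sufficiently large $k$, there is a $G(k)$-hard game of size at most $k$ that has a representation in a matrix algebra.
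\end{lemma}

\begin{proof}
We describe a program with input $j\in\mathbb N$. By Kleene's recursion theorem, it may use its own code. Let $\mathsf M_j$ be the machine that runs the program on $j$, let $\mathcal G_j$ be the game assigned to $\mathsf M_j$, and put
\[
k_j:=j+\max_{i\le j}\operatorname{size}(\mathcal G_i),
\qquad
m_j:=\max_{k\le k_{j+1}}G(k).
\]
These objects are computed from the code, without running the machines. On input $j$, the program decides whether $\mathcal G_j$ is $m_j$-hard. It halts if so, and loops forever otherwise.

If $\mathsf M_j$ did not halt, then $\mathcal G_j$ would not be $m_j$-hard, contrary to Theorem~\ref{th-mip}(2). So $\mathsf M_j$ halts. Therefore $\mathcal G_j$ is $m_j$-hard and, by Theorem~\ref{th-mip}(1), has a matrix representation. The sequence $(k_j)$ is strictly increasing, and $\mathcal G_j$ serves for all $k\in[k_j,k_{j+1}]$.
\end{proof}

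\subsection{An inequality for linear maps into $S_p^m$}

Fix a game of size at most $k$, where $k\ge2$. Let $V$ be the real vector space with a basis consisting of the symbols $\mathbf 1$ and $e^s_a$, where $s\in[n]$ and $1\le a<l$. Then $d:=\dim V\le k^2$. Put
\[
e^s_l:=\mathbf 1-\sum_{a<l}e^s_a,
\qquad
u^s_a:=e^s_1+\cdots+e^s_a,
\]
so that $u^s_l=\mathbf 1$. Let $\mathcal P$ be the family formed by the pairs
\[
(u^s_{a-1},e^s_a),\quad s\in[n],\ 2\le a\le l,
\qquad\text{and}\qquad
(e^s_a,e^t_b),\quad(s,t,a,b)\in L.
\]
It has at most $2k^4$ members. For a linear map $T$ from $V$ to a normed or quasi-normed space, define
\[
\Lambda(T):=\sum_{s=1}^n\sum_{a=1}^l\bigl(\|Te^s_a\|^p+\|Tu^s_a\|^p\bigr),
\qquad
\Delta(T):=\sum_{(v,w)\in\mathcal P}\Delta(Tv,Tw).
\]
A representation in a tracial algebra $\mathcal M_0$ defines a linear map $J_0\colon V\to\mathcal M_0$ by $J_0e^s_a=P^s_a$. It sends $\mathbf 1$ to $1$, and each pair in $\mathcal P$ to a pair of mutually orthogonal projections. Hence
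\begin{equation}\label{eq-exact}
\Delta(J_0)=0\quad\text{and}\quad\Lambda(J_0)\ge1.
\end{equation}

\begin{lemma}\label{lem-inequality}
There is $c_0(p)\in(0,1)$ such that, with $\theta:=c_0(p)k^{-36}$, the following holds. If the game is $m$-hard, then
\[
\Delta(T)\ge\theta\Lambda(T)
\]
for every linear map $T\colon V\to S_p^m$.
\end{lemma}

\begin{proof}
Suppose not. By homogeneity, we may assume that $\Lambda(T)=1$ and $\Delta(T)<\theta$. Theorem~\ref{th-clarkson} then applies to the image of every pair in $\mathcal P$, and every term of $\Delta(T)$ lies in $[0,\theta)$. Put
\[
\xi:=|T\mathbf 1|^q,\qquad
\xi^s_a:=|Te^s_a|^q,\qquad
\zeta_s:=\sum_{a=1}^l\xi^s_a.
\]
Then $\|\xi\|_2\le1$, $\|\xi^s_a\|_2\le1$, and
\begin{equation}\label{eq-orth}
\tr(\xi^s_a\xi^t_b)\le C(p)\theta^{1/2}\quad\forall(s,t,a,b)\in L.
\end{equation}
Adding the estimates for the pairs $(u^s_{b-1},e^s_b)$ with $2\le b\le a$, we get
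\begin{equation}\label{eq-sum}
\Bigl\||Tu^s_a|^q-\sum_{b\le a}\xi^s_b\Bigr\|_2\le\rho:=C_1(p)k\theta^{1/4}.
\end{equation}
In particular, $\|\xi-\zeta_s\|_2\le\rho$. We take $c_0(p)$ so small that $\rho\le1/(10k)$.

Both $\xi^s_a$ and $\sum_{b\le a}\xi^s_b$ are dominated by $\zeta_s$. By \eqref{eq-sum}, each of the at most $2k^2$ terms of $\Lambda(T)$ is therefore at most $(\|\xi\|_2+2\rho)^2$. Consequently,
\begin{equation}\label{eq-xi}
\|\xi\|_2\ge\frac1{\sqrt2\,k}-\frac1{5k}\ge\frac1{2k}.
\end{equation}

We now build a strategy, following the description of quantum correlations by Gram matrices of positive matrices \cite{SV}. Let $E^s_a:=\zeta_s^{-1/2}\xi^s_a\zeta_s^{-1/2}$, with the inverse taken on the range of $\zeta_s$, and add the projection onto $\ker\zeta_s$ to $E^s_1$. Then
\[
E^s_a\ge0,\qquad\sum_aE^s_a=I,\qquad\zeta_s^{1/2}E^s_a\zeta_s^{1/2}=\xi^s_a.
\]
To replace $\zeta_s$ by $\xi$, we use the Powers--St{\o}rmer type inequality
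\[
\|A-B\|_4^2\le\|A^2-B^2\|_2\quad\forall A,B\ge0.
\]
To verify it, let $z$ be a unit eigenvector of $A-B$ with eigenvalue $\lambda$. Then
\[
|\langle(A^2-B^2)z,z\rangle|=|\lambda|\,\langle(A+B)z,z\rangle\ge\lambda^2,
\]
and it remains to square and sum over an orthonormal eigenbasis.

Put $\eta^s_a:=\xi^{1/2}E^s_a\xi^{1/2}$. Then $0\le\eta^s_a\le\xi$, so $\|\eta^s_a\|_2\le1$. By H\"older's inequality,
\[
\|\eta^s_a-\xi^s_a\|_2
\le\|\xi^{1/2}-\zeta_s^{1/2}\|_4\bigl(\|\xi^{1/2}\|_4+\|\zeta_s^{1/2}\|_4\bigr)
\le3\rho^{1/2}.
\]
Together with \eqref{eq-orth}, this gives, for $(s,t,a,b)\in L$,
\[
\tr(E^s_a\xi E^t_b\xi)=\tr(\eta^s_a\eta^t_b)
\le C(p)\theta^{1/2}+6\rho^{1/2}
\le C_2(p)k^{1/2}\theta^{1/8}.
\]
Each pair of questions has at most $k^2$ losing pairs of answers. By \eqref{eq-xi}, the strategy formed by $\xi/\|\xi\|_2$ and the matrices $E^s_a$ has loss at most
\[
4C_2(p)k^{9/2}\theta^{1/8}=4C_2(p)c_0(p)^{1/8}.
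\]
For small $c_0(p)$ this is less than $1/2$, which contradicts $m$-hardness.
\end{proof}

\begin{lemma}\label{lem-tensor}
Assume that the game is $m$-hard. Let $(\mathcal M,\tau)$ be a tracial algebra, and let $J\colon V\to\mathcal M$ be a linear map such that
\[
\max_{s,a}\max\{\|Je^s_a\|_\infty,\|Ju^s_a\|_\infty\}\le1,
\qquad
\Lambda(J)\ge\frac12,
\qquad
\Delta(J)\le\frac\theta4.
\]
Then, for every $r\in\mathbb N$, the space $X_r:=J^{\otimes r}(V^{\otimes r})\subset L_p(\mathcal M^{\otimes r})$ satisfies
\[
D_p(X_r,m)\ge\exp\bigl(c(p)rk^{-40}\bigr).
\]
\end{lemma}

\begin{proof}
Sort the terms of $\theta\Lambda-\Delta$ by sign and absorb their coefficients into the vectors. This gives finite families $(v_i)$ and $(w_j)$ in $V$ such that
\[
\theta\Lambda(T)-\Delta(T)=\sum_i\|Tv_i\|^p-\sum_j\|Tw_j\|^p
\]
for every linear map $T$, the second sum consisting of the positive terms of $\Delta(T)$. Let
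\[
\alpha:=\sum_i\|Jv_i\|_{L_p(\tau)}^p,
\qquad
\beta:=\sum_j\|Jw_j\|_{L_p(\tau)}^p.
\]
The assumptions give $\alpha-\beta\ge\theta/4$ and $\beta\le2^{p+1}|\mathcal P|\le2^{p+2}k^4$. Hence
\begin{equation}\label{eq-gap}
\alpha>0\quad\text{and}\quad\alpha\ge\bigl(1+c(p)k^{-40}\bigr)\beta.
\end{equation}

By Lemma~\ref{lem-inequality}, $\sum_i\|Tv_i\|_p^p\le\sum_j\|Tw_j\|_p^p$ for all linear $T\colon V\to S_p^m$. If $U\colon V^r\to S_p^m$ is $r$-linear, we apply this to one variable at a time, with the other variables fixed, and obtain
\begin{equation}\label{eq-multi}
\sum_{i_1,\ldots,i_r}\|U(v_{i_1},\ldots,v_{i_r})\|_p^p
\le
\sum_{j_1,\ldots,j_r}\|U(w_{j_1},\ldots,w_{j_r})\|_p^p.
\end{equation}

Let the maps $T_\omega$ satisfy \eqref{eq-def} on $X_r$. Apply \eqref{eq-multi} to
\[
U_\omega(z_1,\ldots,z_r):=T_\omega(Jz_1\otimes\cdots\otimes Jz_r)
\]
and integrate in $\omega$. The $L_p$ norm of an elementary tensor is the product of the norms of its factors. So the integral of the left side is at least $\alpha^r$, and that of the right side is at most $K^p\beta^r$. By \eqref{eq-gap}, $K^p\ge(1+c(p)k^{-40})^r$.
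\end{proof}

\subsection{Proof of Theorem \ref{th-main}}

Put $h:=\lceil2p\rceil+43$. Let $N_k$ be the least integer $N\ge k^h$ with $g(N)\ge k^{42}$. This sequence is computable, nondecreasing and unbounded. Hence
\[
G(k):=\max_{N\le N_{k+1}}F(N)
\]
is computable. Given a large $N$, choose $k$ with $N_k\le N<N_{k+1}$. Then $k$ is also large. Lemma~\ref{lem-hard} gives an $F(N)$-hard game of size at most $k$ with a representation in a matrix algebra $\mathcal M_0$.

The map $J_0$ would already give the required distortion. To obtain \eqref{eq-nik} as well, we add a small commutative summand. Let $J_1\colon V\to\mathbb C^d$ list the coordinates of a vector in the basis of $V$, where the algebra $\mathbb C^d$ carries the uniform trace. Put $\kappa:=k^{-41}$, give the summands of $\mathcal M:=\mathcal M_0\oplus\mathbb C^d$ the weights $1-\kappa$ and $\kappa$, and let $J:=J_0\oplus J_1$.

The vectors $e^s_a$ and $u^s_a$ have coordinates in $\{0,\pm1\}$, so their images under $J$ are contractions. By \eqref{eq-exact},
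\[
\Lambda(J)\ge1-\kappa\ge\frac12,
\qquad
\Delta(J)=\kappa\Delta(J_1)\le2^{p+2}k^{-37}\le\frac\theta4
\]
for large $k$. We apply Lemma~\ref{lem-tensor} with
\[
r:=\Bigl\lfloor\frac{\log N}{h\log k}\Bigr\rfloor\ge\frac{\log N}{2h\log k}.
\]
For large $k$, it gives
\begin{equation}\label{eq-final}
D_p(X_r,F(N))\ge N^{c(p)k^{-41}}>N^{k^{-42}}\ge N^{1/g(N)}.
\end{equation}

Let $f=J^{\otimes r}z\in X_r$, and let $\mu$ be the largest absolute value of a coordinate of $z$ in the product basis. The basis vectors are mapped to contractions, so $\|f\|_\infty\le d^r\mu$. The summand $(\mathbb C^d)^{\otimes r}$ of $\mathcal M^{\otimes r}$ gives $\|f\|_{L_p(\tau)}^p\ge(\kappa/d)^r\mu^p$. Therefore
\[
\|f\|_\infty^p\le(d^{p+1}/\kappa)^r\|f\|_{L_p(\tau)}^p
\le k^{hr}\|f\|_{L_p(\tau)}^p\le N\|f\|_{L_p(\tau)}^p.
\]

We have $\dim X_r=d^r<N$. Let
\[
X:=X_r\oplus\mathbb R^{N-d^r}\subset\mathcal M^{\otimes r}\oplus\mathbb C^{N-d^r},
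\]
where each summand has weight $1/2$ and the second one carries the uniform trace. Then $X$ is an $N$-dimensional space of self-adjoint elements. It satisfies \eqref{eq-nik} and inherits \eqref{eq-final}. The ambient algebra is a direct sum of matrix algebras with rational weights. Repeating its blocks with suitable multiplicities, we realize it, with the same trace, inside a single matrix algebra.
\qed

\subsection{Proofs of Corollaries \ref{cor-embedding} and \ref{cor-metric}}

On a fixed matrix algebra, $\|\cdot\|_{L_p(\tau)}$ is a constant multiple of $\|\cdot\|_p$. So Corollary~\ref{cor-embedding} for real scalars follows from Theorem~\ref{th-main} with any $g$ for which $N^{1/g(N)}\to\infty$. For complex scalars, take the complex span of $X$, which has complex dimension $N$.

For Corollary~\ref{cor-metric} we use a version of Bourgain's discretization theorem due to Giladi, Naor and Schechtman \cite{GNS}. We include a proof of the case we need.

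\begin{lemma}\label{lem-net}
Let $p\ge1$, $K\ge1$, and let $X$ be a real normed space of dimension $N\ge2$ with unit ball $B_X$. Let $\mathcal N$ be a maximal $1$-separated subset of $21KN^2B_X$. If $\mathcal N$ embeds into $S_p^m$ with distortion at most $K$, then $D_p(X,m)\le8K$.
\end{lemma}

\begin{proof}
Rescale the embedding and compose it with a Borel nearest point map. This gives a map $\varphi$ on $21KN^2B_X$ with
\[
K^{-1}(\|x-y\|-2)\le\|\varphi(x)-\varphi(y)\|_p\le\|x-y\|+2.
\]
For $x\in W:=20KN^2B_X$, let $\Phi(x)$ be the mean of $\varphi$ over $x+NB_X$. Then $\|\Phi(x)-\varphi(x)\|_p\le2N$.

Fix a unit vector $v$ and write
\[
NB_X=\{z+tv\colon z\in Z,\ \alpha(z)\le t\le\beta(z)\},
\]
where $Z$ is the projection of $NB_X$ along $v$ onto a complementary hyperplane. The function $\beta-\alpha$ is concave and nonnegative, and equals $2N$ at the origin. Comparison with a cone shows that its mean over $Z$ is at least $2$. If $t>0$ and $x,x+tv\in W$, then $\Phi(x+tv)-\Phi(x)$ equals
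\[
\frac{\int_Z\int_0^t\bigl[\varphi(x+z+(\beta(z)+u)v)-\varphi(x+z+(\alpha(z)+u)v)\bigr]\,du\,dz}{\int_Z(\beta-\alpha)\,dz}.
\]
The integrand in the numerator has norm at most $\beta-\alpha+2$. Thus $\Phi$ is $2$-Lipschitz. Its derivative exists almost everywhere in $W$ and has norm at most $2$.

Let $\ell:=10KN$ and $x\in(1-\frac1{2N})W$. Then $x+\ell v\in W$ and
\[
\|\Phi(x+\ell v)-\Phi(x)\|_p\ge10N-2-4N\ge\frac{\ell}{2K}.
\]
So, for almost every such $x$, the mean of $\|\Phi'(x+tv)v\|_p$ over $t\in[0,\ell]$ is at least $1/(2K)$. Integrate in $x$ and use $(1-\frac1{2N})^N\ge\frac12$. For the uniform probability measure $\nu$ on $W$, we obtain
\[
\frac1{4K}\le\int_W\|\Phi'(x)v\|_p\,\nu(dx)
\le\Bigl(\int_W\|\Phi'(x)v\|_p^p\,\nu(dx)\Bigr)^{1/p}\le2.
\]
Hence the maps $T_x:=4K\Phi'(x)$ satisfy \eqref{eq-def} with $8K$ in place of $K$.
\end{proof}

To prove (1), put
\begin{align*}
F_1(N)&:=\max\{F(n)\colon n<2^{(N+1)^2}\},\\
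g_1(N)&:=\max\Bigl\{1,\min\bigl\{\lfloor g(2^{N^2})/6\rfloor,\lfloor\sqrt{\log_2N}\rfloor\bigr\}\Bigr\}.
\end{align*}
For large $n$, let $N:=\lfloor\sqrt{\log_2n}\rfloor$ and $K:=(\log_2n)^{1/g(n)}$. Then
\[
K\le N^{3/g(n)}\le N^{1/(2g_1(N))}
\quad\text{and}\quad
8\le N^{1/(2g_1(N))}.
\]
Take the space $X$ given by Theorem~\ref{th-main} for $F_1$ and $g_1$, and equip it with the Schatten norm. Then $D_p(X,F(n))>8K$. So the set $\mathcal N$ of Lemma~\ref{lem-net} does not embed into $S_p^{F(n)}$ with distortion at most $K$. By comparison of volumes, $|\mathcal N|\le(43N^3)^N\le n$, and the diameter of $\mathcal N$ is at most $42N^3\le n$.

To prove (2), suppose that the algorithm exists. Given $n$, run it on the finitely many metric spaces with at most $n$ points and nonzero distances in $[n]$. Every accepted space embeds into $S_p$ with distortion at most $K$. After truncation and rounding, it embeds into some $S_p^m$ with distortion less than $2K$, by matrices with entries in $\mathbb Q+\mathrm i\mathbb Q$. The norms of such matrices can be computed to any precision, so an exhaustive search finds an embedding. Let $F(n)$ be the largest value of $m$ found in this way. The function $F$ is computable.

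Now take a set from (1) for this $F$, with $g$ chosen so that $(\log_2n)^{1/g(n)}\to\infty$. Rounding its distances up to integers gives a metric and multiplies each distance by a factor in $[1,2]$. The rounded space is therefore accepted. Hence the set embeds into $S_p^{F(n)}$ with distortion less than $4K$, which is impossible for large $n$.
\qed

\subsection{Proof of Theorem \ref{th-representability}}

We first find a game that is $m$-hard for every $m$ and has a representation in some tracial algebra. This is the known argument by which \cite{MIP} settles the Connes embedding problem.

Given a game, regard the $P^s_a$ as self-adjoint noncommuting letters. For $j\in\mathbb N$, consider the following system for complex unknowns $\phi(w)$ indexed by the words of length at most $2j$:
\begin{itemize}
\item $\phi(1)=1$, $|\phi(w)|\le1$, and $\phi(vw)=\phi(wv)$;
\item the matrix $(\phi(v^*w))$, indexed by the words of length at most $j$, is positive;
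\item the linear extension of $\phi$ vanishes on all products $vRw$ of degree at most $2j$, where $R$ is one of $(P^s_a)^2-P^s_a$, $\sum_aP^s_a-1$, or $P^s_aP^t_b$ with $(s,t,a,b)\in L$.
\end{itemize}
A representation gives a solution for every $j$. Conversely, if all these systems are solvable, then compactness gives a positive tracial functional defined on all words. The Gelfand--Naimark--Segal construction turns it into a representation in a tracial algebra.

The solvability of each system is decidable. So the machines whose games have no representation can be enumerated by an algorithm. None of them halts, by Theorem~\ref{th-mip}(1). Since the non-halting machines cannot be enumerated, some non-halting machine has a game with a representation in a tracial algebra $\mathcal M_0$. By Theorem~\ref{th-mip}(2), this game is $m$-hard for every $m$.

Fix this game and a bound $k\ge2$ for its size. Let $\mathcal M$ be the tracial tensor product of countably many copies of $\mathcal M_0$. By \eqref{eq-exact}, Lemma~\ref{lem-tensor} applies to $J_0$. Take $r:=\lfloor\log N/(2\log k)\rfloor$. For $N\ge k^2$, the space $X_r\subset L_p(\mathcal M,\tau)$ has dimension at most $N$ and satisfies
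\[
D_p(X_r,m)\ge N^{c(p)}\quad\forall m\in\mathbb N.
\]
Finally, the upper left $m\times m$ corners of a linear map $X_r\to S_p$ converge to it uniformly on the unit ball. So the same bound holds for embeddings into $S_p$. For complex scalars, take the complex span of $X_r$.
\qed

\section{Stability of Clarkson's inequality}\label{sect-clarkson}

Recall that $q=p/2\ne1$ and $\sigma=\operatorname{sign}(q-1)$. Let $A$ and $B$ be positive matrices with orthonormal eigenbases $(y_i)$, $(z_j)$ and eigenvalues $(\lambda_i)$, $(\mu_j)$. The numbers $w_{ij}:=|\langle y_i,z_j\rangle|^2$ form a doubly stochastic matrix, and
\begin{equation}\label{eq-weights}
\tr\bigl(\phi(A)\psi(B)\bigr)=\sum_{i,j}w_{ij}\phi(\lambda_i)\psi(\mu_j)
\end{equation}
for all functions $\phi,\psi$. Define
\[
\delta(A,B):=\sigma\bigl(\tr(A+B)^q-\tr A^q-\tr B^q\bigr).
\]

\begin{lemma}\label{lem-additive}
For positive matrices $A$ and $B$, one has $\delta(A,B)\ge0$ and
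\[
\bigl[\tr(A^{q/2}B^{q/2})\bigr]^2\le C(p)\,\delta(A,B)\,(\tr A^q+\tr B^q).
\]
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq-min}
\delta(A,B)\ge c(p)\sum_{i,j}w_{ij}\min\{\lambda_i,\mu_j\}^q.
\end{equation}
The lemma then follows from \eqref{eq-weights} and the Cauchy--Schwarz inequality, because
\[
(\lambda\mu)^{q/2}\le\min\{\lambda,\mu\}^{q/2}(\lambda^q+\mu^q)^{1/2}.
\]

Suppose first that $q\ge2$. By Jensen's inequality,
\[
\tr\bigl(A(A+B)^{q-1}\bigr)
\ge\sum_i\lambda_i\bigl(\lambda_i+\langle By_i,y_i\rangle\bigr)^{q-1}
\ge\tr A^q+\tr(A^{q-1}B).
\]
In the same way, $\tr(B(A+B)^{q-1})\ge\tr B^q$. Adding these gives $\delta(A,B)\ge\tr(A^{q-1}B)$, which implies \eqref{eq-min}.

Now let $q<2$. By scaling, there is $c_1(p)>0$ such that, for all $t\ge0$,
\begin{align*}
t^q&=c_1(p)\int_0^\infty\log(1+t/u)\,u^{q-1}\,du&&\text{if }0<q<1,\\
t^q&=c_1(p)\int_0^\infty\bigl(t/u-\log(1+t/u)\bigr)u^{q-1}\,du&&\text{if }1<q<2.
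\end{align*}
The terms linear in $t$ cancel in $\delta(A,B)$. So in both cases
\[
\delta(A,B)=c_1(p)\int_0^\infty
\log\frac{\det(I+A/u)\det(I+B/u)}{\det(I+(A+B)/u)}\,u^{q-1}\,du.
\]
Put $A_u:=A(uI+A)^{-1}$ and $B_u:=B(uI+B)^{-1}$. Then
\[
I+(A+B)/u=(I+A/u)(I-A_uB_u)(I+B/u),
\]
and the eigenvalues of $A_uB_u$ lie in $[0,1)$. Hence the logarithm under the integral equals
\[
-\log\det(I-A_uB_u)\ge\tr(A_uB_u)
\ge\frac14\sum_{i,j}w_{ij}\mathbf 1_{\{u\le\min\{\lambda_i,\mu_j\}\}}.
\]
Integration in $u$ gives \eqref{eq-min}.
\end{proof}

\begin{lemma}\label{lem-roots}
For positive matrices $A$ and $B$,
\[
\bigl\|(A+B)^{q/2}-A^{q/2}-B^{q/2}\bigr\|_2^2\le\delta(A,B)+2\tr(A^{q/2}B^{q/2}).
\]
\end{lemma}

\begin{proof}
We have $\langle(A+B)^{q/2}y_i,y_i\rangle\ge\lambda_i^{q/2}$. For $q\le2$ this follows from the operator monotonicity of $t^{q/2}$, and for $q\ge2$ from Jensen's inequality. Thus
\[
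\tr\bigl((A+B)^{q/2}A^{q/2}\bigr)\ge\tr A^q,
\]
and the same holds with $A$ and $B$ interchanged. Expanding the square, we see that the left side of the asserted inequality is at most
\[
\tr(A+B)^q-\tr A^q-\tr B^q+2\tr(A^{q/2}B^{q/2}).
\]
The first three terms add up to $\sigma\delta(A,B)\le\delta(A,B)$.
\end{proof}

The last lemma is a form of Klein's inequality with a remainder term.

\begin{lemma}\label{lem-klein}
Let $Z_+$ and $Z_-$ be positive matrices, and let $Z:=(Z_++Z_-)/2$. Then
\[
\bigl\|Z_+^{q/2}-Z^{q/2}\bigr\|_2^2
\le C(p)\,\sigma\Bigl(\frac{\tr Z_+^q+\tr Z_-^q}{2}-\tr Z^q\Bigr).
\]
\end{lemma}

\begin{proof}
By continuity, we may assume that $Z$ is invertible. The function $\sigma(t^q-1-q(t-1))$ is positive on $[0,\infty)\setminus\{1\}$. It has a zero of order exactly two at $t=1$, and it grows like $t^{\max\{1,q\}}$ at infinity. So it is at least $c(p)(t^{q/2}-1)^2$. By homogeneity,
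\[
(\lambda^{q/2}-\mu^{q/2})^2\le C(p)\,\sigma\bigl(\lambda^q-\mu^q-q\mu^{q-1}(\lambda-\mu)\bigr)
\quad\forall\lambda\ge0,\ \mu>0.
\]
Applying \eqref{eq-weights} to the pairs $(Z_\pm,Z)$, we obtain
\[
\bigl\|Z_\pm^{q/2}-Z^{q/2}\bigr\|_2^2
\le C(p)\,\sigma\tr\bigl(Z_\pm^q-Z^q-qZ^{q-1}(Z_\pm-Z)\bigr).
\]
When these two inequalities are added, the terms containing $Z^{q-1}$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-clarkson}]
Let $A:=x^*x$, $B:=y^*y$ and $Z_\pm:=|x\pm y|^2$. Then $Z=A+B$ and
\[
\Delta(x,y)=\sigma\Bigl(\frac{\tr Z_+^q+\tr Z_-^q}{2}-\tr Z^q\Bigr)+\delta(A,B).
\]
By Lemmas~\ref{lem-klein} and~\ref{lem-additive}, both terms are nonnegative. So $\Delta:=\Delta(x,y)\ge0$, and each term is at most $\Delta$. Lemma~\ref{lem-additive} gives
\[
\tr(|x|^q|y|^q)=\tr(A^{q/2}B^{q/2})\le C(p)\Delta^{1/2}.
\]
By Lemmas~\ref{lem-klein} and~\ref{lem-roots},
\begin{align*}
\bigl\||x+y|^q-|x|^q-|y|^q\bigr\|_2^2
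&\le2\bigl\|Z_+^{q/2}-Z^{q/2}\bigr\|_2^2+2\bigl\|Z^{q/2}-A^{q/2}-B^{q/2}\bigr\|_2^2\\
&\le C(p)\bigl(\Delta+\Delta^{1/2}\bigr).
\end{align*}
Since $\Delta\le\max\{2,2^p\}$, the theorem follows.
\end{proof}

\section{Sharpness examples}\label{sect-examples}

\begin{example}
The exponents $p=2$ and $p=\infty$ must be excluded. The matrices supported in the first row of $S_p^N$ form an isometric copy of $\ell_2^N$, so $m_2(N,1)\le N$. For any $N$-dimensional real normed space, the dual unit sphere has a $1/2$-net with at most $5^N$ elements. Placing these functionals on the diagonal gives $m_\infty(N,2)\le5^N$.
\end{example}

\begin{example}
The computability of $F$ cannot be dropped. Let $p\ge1$ and $K>1$. The Banach--Mazur compactum is totally bounded. So there are finitely many $N$-dimensional subspaces of $S_p$ such that every other one is within distance $\sqrt K$ of one of them. By truncation, each of these finitely many spaces embeds into some $S_p^m$ with distortion at most $\sqrt K$. Thus $m_p(N,K)$ is finite for every $N$.
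\end{example}

\begin{example}
Let $p\ge1$. By John's theorem, every $N$-dimensional normed space embeds into the first row of $S_p^N$ with distortion at most $\sqrt N$. By Bourgain's theorem \cite{Bou}, every $n$-point metric space embeds into the first row of $S_p^n$ with distortion $O(\log n)$. Hence the exponent $1/g$ cannot be replaced by $1/2$ in Theorem~\ref{th-main}, or by a constant larger than $1$ in Corollary~\ref{cor-metric}(1). We do not know whether it can be replaced by a small constant $c(p)>0$, as in Theorem~\ref{th-representability}.
\end{example}

\section*{Use of AI Tools}

The arguments and the text of this paper were produced by an AI system.

\end{document}
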